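\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}

\begin{document}

\baselineskip=15.5pt

\title[Fujiki manifolds with vanishing first Chern class]{Fujiki manifolds with vanishing first Chern class: local homogeneity and decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32J27, 32Q25, 53C07, 53C10}

\keywords{Fujiki class $\mathcal C$; holomorphic geometric structure; Bochner principle; Beauville--Bogomolov decomposition.}


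\begin{abstract}
Let $X$ be a compact complex manifold in Fujiki class $\mathcal C$, of any dimension, whose first Chern class vanishes. We prove that $TX$ is polystable for every Gauduchon metric. Consequently, all holomorphic geometric structures of affine type are locally homogeneous on the whole of $X$, as Biswas and Dumitrescu expected. We then prove that a finite \'etale cover of $X$ is a product of a torus, irreducible Calabi--Yau manifolds and irreducible holomorphic symplectic manifolds. If $X$ has a rigid holomorphic geometric structure of affine type, only the torus occurs. The proofs use neither minimal models nor Ricci-flat metrics.
\end{abstract}

\maketitle

\section{Introduction}

Yau's theorem has two basic consequences for a compact K\"ahler manifold with vanishing first Chern class. One is the Bochner principle: holomorphic tensors are parallel, so a nonzero one has no zeros. The other is the Beauville--Bogomolov decomposition \cite{Be,Bo}. Dumitrescu deduced from the first that holomorphic geometric structures of affine type on such a manifold are locally homogeneous. He deduced from the second that rigid ones exist only on finite quotients of tori \cite{D1}. (The definitions are recalled in Section \ref{s:prelim}.) This led Biswas and Dumitrescu to the following.

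\begin{question}[\cite{BD2}]\label{q}
Does triviality of the canonical bundle of a compact complex manifold force its holomorphic geometric structures of affine type to be locally homogeneous?
\end{question}

They expected a positive answer in Fujiki class $\mathcal C$, that is, for manifolds bimeromorphic to compact K\"ahler manifolds. Three partial results are known. The answer is yes if the tangent bundle is assumed to be polystable for some Gauduchon metric \cite{BD1}. If there is a nef class of positive volume, local homogeneity holds on a Zariski open subset \cite{BDG}. For Moishezon manifolds, and in dimension at most four, it holds outside a subset of codimension two \cite{BCDG}.

Our first result settles Question \ref{q} for the entire class.

\begin{theorem}\label{t:main}
Let $X$ be a compact connected complex manifold in class $\mathcal C$ with $c_1(X)=0$ in $H^2(X,\mathbb R)$. Then the following hold.
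\begin{enumerate}
\item[(i)] The bundle $TX$ is polystable for every Gauduchon metric on $X$.
\item[(ii)] A holomorphic tensor on $X$ which vanishes at one point is identically zero.
\item[(iii)] Every holomorphic geometric structure of affine type on $X$ is locally homogeneous on all of $X$.
\end{enumerate}
\end{theorem}

Call a compact manifold with trivial canonical bundle \emph{irreducible Calabi--Yau} if it has dimension at least three and, on each of its connected finite \'etale covers, a volume form generates the algebra of holomorphic forms. Call it \emph{irreducible holomorphic symplectic} if it has a holomorphic symplectic form generating that algebra on each such cover.

\begin{theorem}\label{t:dec}
Let $X$ be as in Theorem \ref{t:main}. Then some finite \'etale cover of $X$ is biholomorphic to
$$T\times\prod_i Y_i\times\prod_j Z_j\, ,$$
where $T$ is a compact complex torus, each $Y_i$ is an irreducible Calabi--Yau Moishezon manifold, and each $Z_j$ is an irreducible holomorphic symplectic manifold in class $\mathcal C$.
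\end{theorem}

Biswas, Cao, Dumitrescu and Guenancia conjectured this decomposition, and proved it for Moishezon manifolds and in dimension at most four \cite{BCDG}. They pass to a singular minimal model and apply \cite{HP,BGL} to it. As they observe, their method works whenever a minimal model exists. Recent announcements on the K\"ahler minimal model program, notably by Hacon and Xie, may therefore give a second route to Theorem \ref{t:dec}; they are not used here. The conjecture in \cite{BCDG} also predicts K\"ahler models with terminal singularities for the factors. For the $Y_i$ this is contained in \cite{BCDG}, and we do not address it for the $Z_j$. Notice that Theorem \ref{t:main} goes beyond \cite{BCDG} already for Moishezon manifolds, where minimal models were available.

For rigid structures, the conclusion previously known in every dimension was that the fundamental group is infinite \cite{BD2,BCDG}. We obtain a classification.

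\begin{corollary}\label{c:rigid}
Let $X$ be as in Theorem \ref{t:main}. If $X$ carries a rigid holomorphic geometric structure of affine type, then it is a finite \'etale quotient of a compact complex torus.
\end{corollary}

The main theorem of \cite{BD2} on torus bundles also extends.

\begin{corollary}\label{c:bundle}
Let $X$ be as in Theorem \ref{t:main}. On any holomorphic principal bundle over $X$ whose group is a compact complex torus, all holomorphic geometric structures of affine type are locally homogeneous.
\end{corollary}

Some hypothesis on $X$ is necessary. In Section \ref{s:ex} we show that outside class $\mathcal C$ local homogeneity fails, from dimension five on, even for holomorphic Riemannian metrics.

Our plan follows the one used for singular projective varieties in \cite{Dr,GGK,HP}: first split the tangent bundle, then prove that the summands have compact leaves. The tool for compactness is Ou's K\"ahler version \cite{Ou} of the algebraicity criterion of Bost, Bogomolov--McQuillan and Campana--P\u{a}un (see also \cite{CP,CaP}). We adapt it to class $\mathcal C$ in Section \ref{s:fol}. Together with a duality argument from \cite{Bo,LPT}, it yields Theorem \ref{t:main}.

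We then replace the missing Ricci-flat metric by a Hermitian--Einstein metric on $TX$. This metric is smooth on all of $X$, but its connection has torsion, so the theorems of Berger and de Rham do not apply to it. We determine its holonomy from the Atiyah class (Proposition \ref{p:hol}). A maximum principle on the projectivized bundle (Lemma \ref{l:max}) takes the place of the restriction to curves used in \cite{HP}.

\section{Geometric structures and stability}\label{s:prelim}

Manifolds are connected, and $dd^c=\frac{i}{\pi}\partial\overline\partial$. Throughout, $X$ is a compact complex manifold of dimension $n$. We assume $n\geq 2$, since our results are clear for curves.

A \emph{holomorphic geometric structure} of order $k$ on $X$ is a holomorphic map from the bundle of $k$-frames of $X$ to an algebraic variety $Z$. The map is required to be equivariant for an algebraic action on $Z$ of the structure group of that bundle \cite{Gr}. The structure is of \emph{affine type} if $Z$ is affine. It is \emph{locally homogeneous} if the local biholomorphisms preserving it act transitively on $X$. Rigidity is meant in the sense of \cite{Gr}. We only use that the local Killing fields of a rigid structure form a local system of finite rank, and that they span $TX$ when the structure is locally homogeneous.

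\begin{lemma}[{\cite[Lemma 3.2]{D1}}]\label{l:dum}
Suppose that, for all $a,b\geq 0$, every nonzero holomorphic section of $TX^{\otimes a}\otimes T^*X^{\otimes b}$ is nowhere zero. Then all holomorphic geometric structures of affine type on $X$ are locally homogeneous.
\end{lemma}

Suppose that $X$ is in class $\mathcal C$, so that it has a K\"ahler modification \cite{Va}. Holomorphic forms on $X$ are then closed, and $b_1(X)=2h^0(X,\Omega^1_X)$. For a unitary flat line bundle $A$, conjugation gives a bijection
\begin{equation}\label{e:hodge}
H^0(X,\Omega^p_X\otimes A^{-1})\,\longrightarrow\, H^p(X,A)\, .
\end{equation}
Indeed, this holds on K\"ahler manifolds, and modifications change neither side. If moreover $c_1(X)=0$ in $H^2(X,\mathbb R)$, then $K_X$ has finite order \cite{To}.

\begin{theorem}[{\cite[Theorems 5.1 and 7.8]{Ca}; see also \cite{CCE}}]\label{t:camp}
If $X$ is in class $\mathcal C$ and has Kodaira dimension zero, then every finite dimensional complex representation of $\pi_1(X)$ has virtually abelian image. In particular, the image is finite if all finite \'etale covers of $X$ have $b_1=0$.
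\end{theorem}

A Hermitian form $\omega$ on $X$ is \emph{Gauduchon} if $dd^c\omega^{n-1}=0$. Such forms always exist, and every positive definite $dd^c$-closed $(n-1,n-1)$-form is the $(n-1)$-th power of one. A torsion-free coherent sheaf $F$ has degree $\deg_\omega F=\int_X c_1(\det F,h)\wedge\omega^{n-1}$, independent of the metric $h$ on $\det F$. Slopes and stability are defined as usual \cite{LT}, and Harder--Narasimhan filtrations exist \cite{Br}. We write $\mu_{\min}$ for the least slope of a nonzero torsion-free quotient.

Let $(E,h)$ be a Hermitian holomorphic vector bundle with Chern curvature $\Theta$. Its \emph{mean curvature} $\mathcal K_h$ is defined by
$$\frac{i}{2\pi}\Theta\wedge\omega^{n-1}\,=\,\mathcal K_h\,\frac{\omega^n}{\int_X\omega^n}\, .$$
If $\mathcal K_h\geq c\,{\rm Id}$, then $\mu_{\min}(E)\geq c$. If $\mathcal K_h=0$, then all holomorphic sections of $E$ are parallel \cite{LT}.

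\begin{theorem}\label{t:metric}
Let $E$ be a holomorphic vector bundle on a compact Gauduchon manifold.
\begin{enumerate}
\item[(i)] {\rm (\cite{LY})} If $E$ is polystable of degree zero, it has a metric with $\mathcal K_h=0$.
\item[(ii)] {\rm (\cite{LZZ})} For every $c<\mu_{\min}(E)$, it has a metric with $\mathcal K_h\geq c\,{\rm Id}$.
\end{enumerate}
\end{theorem}

Let $\PP(E)$ be the bundle of lines in $E$, and let $\eta=dd^c\log|v|_h$, a closed form on $\PP(E)$. The Chern connection splits the tangent bundle of $\PP(E)$ into vertical and horizontal parts, and accordingly $\eta=\eta_V+\eta_H$. Here $\eta_V$ is the Fubini--Study form of the fibers, and
\begin{equation}\label{e:eta}
\eta_H([v])\,=\,-\frac{1}{2\pi}\,\frac{\langle i\Theta v,v\rangle}{|v|^2}\, .
\end{equation}
We abbreviate plurisubharmonic to psh. A quasi-psh function $u\not\equiv-\infty$ is called $\eta$-psh if $\eta+dd^cu\geq 0$.

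\begin{definition}
The dual $E^*$ is \emph{pseudoeffective} if there is an $\eta$-psh function on $\PP(E)$. This does not depend on $h$.
\end{definition}

\begin{lemma}\label{l:max}
Let $(E,h)$ be a Hermitian holomorphic vector bundle on a compact Gauduchon manifold, with $E^*$ pseudoeffective.
\begin{enumerate}
\item[(i)] The mean curvature $\mathcal K_h$ is not everywhere positive definite.
\item[(ii)] If $\mathcal K_h=0$, there is a nonempty closed set $\Sigma\subset\PP(E)$, invariant under parallel transport, such that $\langle\Theta v,v\rangle=0$ for all $[v]\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be $\eta$-psh, and let $\Sigma$ be the nonempty closed set on which $u$ is maximal. Near a point of $\Sigma$ write $\eta=dd^c\rho$. The smooth function $\rho+\max u$ dominates the psh function $\rho+u$, with equality at that point. The sub-mean value inequality therefore gives $\eta\geq 0$ at the point. By \eqref{e:eta}, we have $\langle i\Theta v,v\rangle\leq 0$ for $[v]\in\Sigma$. Taking the trace with respect to $\omega$ proves (i). If $\mathcal K_h=0$, this seminegative form has trace zero, so it vanishes.

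It remains to show that $u$ is invariant under parallel transport when $\mathcal K_h=0$. Let $r$ be the rank of $E$, and put $\Xi=\eta^{r-1}\wedge\omega^{n-1}$. Then $dd^c\Xi=0$. Since $\eta_H\wedge\omega^{n-1}=0$, we also have
$$\Xi\,=\,\eta_V^{r-1}\wedge\omega^{n-1}\,\geq\, 0\, ,\qquad \eta\wedge\Xi\,=\,0\, .$$
For a real function $w$, the form $dw\wedge d^cw\wedge\Xi$ is the squared norm of the horizontal derivative of $w$, multiplied by a fixed volume form.

Locally, $u$ is a decreasing limit of smooth $\eta$-psh functions $u_k$. They satisfy $dd^cu_k\wedge\Xi\geq 0$, and hence
\begin{equation}\label{e:grad}
dd^c(e^{u_k})\wedge\Xi\,\geq\,4\,d(e^{u_k/2})\wedge d^c(e^{u_k/2})\wedge\Xi\,\geq\, 0\, .
\end{equation}
Thus $dd^c(e^u)\wedge\Xi$ is a positive measure on $\PP(E)$. Its total mass is zero because $dd^c\Xi=0$, so it vanishes. By \eqref{e:grad}, the horizontal derivatives of $e^{u_k/2}$ tend to zero in $L^2_{\rm loc}$.

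Consequently, every smooth horizontal vector field annihilates the distribution $e^{u/2}$, and its flow preserves $u$ almost everywhere. A quasi-psh function equals its essential upper limit at each point, so the flow preserves $u$ everywhere. Apply this to the horizontal lifts of vector fields on the base.
\end{proof}

\section{Fujiki class $\mathcal C$ and holomorphic foliations}\label{s:fol}

In this section $X$ is in class $\mathcal C$, and $F\subset TX$ is a saturated subsheaf of rank $r>0$ which is closed under the Lie bracket. It is a subbundle over a Zariski open set $X_0$ whose complement has codimension at least two. Fix a smooth modification $\pi:X'\to X$, isomorphic over $X_0$, such that $F'=\pi^*F/{\rm torsion}$ is locally free.

The pairs of nearby points lying in a common plaque form a germ $\Lambda\subset X\times X$ of submanifold, of dimension $n+r$, along the diagonal $\Delta_0$ of $X_0$. The normal bundle of $\Delta_0$ in $\Lambda$ is $F|_{X_0}$. Let $M$ be the smallest closed analytic subset of $X\times X$ containing $\Lambda$. By the identity theorem, $M$ is irreducible, and no proper analytic subset of $M$ contains the germ of $\Lambda$ at a point of $\Delta_0$.

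For K\"ahler manifolds the following criterion is due to Ou \cite{Ou}. We give a complete proof in class $\mathcal C$, following his strategy.

\begin{proposition}\label{p:alg}
If $(F')^*$ is not pseudoeffective, then $\dim M=n+r$.
\end{proposition}

We begin with a form of Demailly's concentration of mass \cite{De2}. For an ideal $I$ with local generators $f_l$, write $|I|=(\sum|f_l|^2)^{1/2}$.

\begin{lemma}\label{l:mass}
Let $(N,\omega_N)$ be a compact K\"ahler manifold of dimension $d$. Let $j:(\C^e,0)\to N$ be a holomorphic germ with $e<d$, and let $\lambda>0$. There are a coherent ideal $I$ with zero set $\{j(0)\}$, a number $a>0$ and an $\omega_N$-psh function $\varphi$ such that
$$\varphi\,\leq\, a\log|I|+O(1)\, ,\qquad a\log|I|(j(w))\,\leq\,\lambda\log|w|+O(1)\, .$$
\end{lemma}

\begin{proof}
Put $V=\int_N\omega_N^d$, and choose an integer $A$ with $AV/2\geq\lambda^d$. Take coordinates $z$ centered at $j(0)$. The polynomials in $z$ of degree at most $k$ form a space whose dimension grows like $k^d$. Vanishing of $Q\circ j$ to order $m=Ak$ imposes $O(k^e)$ linear conditions on such a polynomial $Q$. So for large $k$ there is a nonzero solution $Q$. After a linear change of coordinates, $Q(z_1,0,\ldots,0)\not\equiv 0$.

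Take a closed coordinate ball $B$ in which $Q,z_2^m,\ldots,z_d^m$ have no common zero except the origin. Let $I$ be generated by these functions in $B$, and be trivial elsewhere. Then $(dd^c\log|I|)^d$ is a point mass in $B$, of weight at most $km^{d-1}$. Define $a$ by $a^dkm^{d-1}=V/2$. Then $(am)^d=AV/2$, so $am\geq\lambda$. This gives the second inequality.

For large $t$, let $u_t$ be a regularized maximum of $a\log|I|$ and $-t$ on $B$. The smooth form $(dd^cu_t)^d$ has compact support in the interior of $B$, and mass at most $V/2$. By Yau's theorem \cite{Ya}, there are smooth $\omega_N$-psh functions $\varphi_t$ with $\sup\varphi_t=0$ and
$$(\omega_N+dd^c\varphi_t)^d\,=\,(dd^cu_t)^d+c\,\omega_N^d\, ,$$
where $c>0$ is fixed by the total mass. Write $\omega_N=dd^c\rho$ near $B$. On $\partial B$ we have $\rho+\varphi_t\leq u_t+C$, with $C$ independent of $t$. The comparison principle gives the same inequality on $B$. Take for $\varphi$ an $L^1$ limit of a subsequence of the $\varphi_t$.
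\end{proof}

\begin{proof}[Proof of Proposition \ref{p:alg}]
Assume that $\dim M>n+r$. We will show that $(F')^*$ is pseudoeffective.

\emph{Step 1: a big class.} Let $\kappa:Y\to X$ be a modification with a K\"ahler form $\omega_Y$. Let $\theta$ be a smooth form in the Bott--Chern class of the current $\kappa_*\omega_Y$. Then $\kappa^*\theta-\omega_Y$ is cohomologous to an effective exceptional $\mathbb R$-divisor. Let $\theta_2$ be the sum of the two pull-backs of $\theta$ to $X\times X$.

Since $M$ contains the diagonal, it has a strict transform in $Y\times Y$. Resolving the latter gives a modification $\mu:N\to M$ with $N$ K\"ahler. The class of $\mu^*\theta_2$ is the sum of an effective class and a semipositive class of positive volume, so it is big \cite{DP}. Fix a K\"ahler form $\omega_N$ so small that the class of $\mu^*\theta_2-\omega_N$ is big.

Let $\widetilde\Lambda$ be the blow-up of $\Lambda$ along $\Delta_0$, with exceptional divisor $S=\PP(F|_{X_0})$. The natural meromorphic map $j$ from $\widetilde\Lambda$ to $N$ is holomorphic outside codimension two. Fix a point $y\in S$ at which $j$ is holomorphic.

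\emph{Step 2: functions with large Lelong number.} Given $\lambda>0$, apply Lemma \ref{l:mass} to the germ of $j$ at $y$. Let $\sigma:N'\to N$ be a K\"ahler modification on which $I$ becomes the ideal of a divisor $D$. The function $\varphi$ shows that the class $\sigma^*\omega_N-aD$ is pseudoeffective. Hence $\sigma^*\mu^*\theta_2-aD$ is big, and it contains a positive current with analytic singularities \cite{De1}. Adding $a[D]$ to this current, we get a $\sigma^*\mu^*\theta_2$-psh function $\Phi$ on $N'$. Locally, $\Phi$ is the sum of $a\log|I|$ and a quasi-psh function with analytic singularities.

Outside a proper analytic subset of $M$, the map $N'\to M$ is an isomorphism and $\Phi$ is finite. So $\Phi$ defines a $\theta_2$-psh function outside a nowhere dense analytic subset of $\Lambda$. Being bounded above, it extends to $\Lambda$. Its pull-back $\widetilde\Phi$ to $\widetilde\Lambda$ has Lelong number at least $\lambda$ at $y$.

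Let $\nu\geq 0$ be the generic Lelong number of $\widetilde\Phi$ along $S$, and let $t$ be a local equation of $S$. By Siu's decomposition, $\widetilde\Phi-\nu\log|t|$ is again $\theta_2$-psh. It is bounded near a general point of $S$, because the map to $N'$ is holomorphic there and the singularities of $\Phi$ are analytic. So it can be restricted to $S$. A nonzero vector $v\in F|_{X_0}$ is a normal vector to $S$ at $[v]$, and we set
$$\psi(v)\,=\,(\widetilde\Phi-\nu\log|t|)([v])+\nu\log|dt(v)|\, .$$
This is independent of $t$. It is locally bounded above near the zero section, so it extends to the total space of $F|_{X_0}$. It satisfies
$$\psi(cv)=\psi(v)+\nu\log|c|\quad(c\in\C^*)\, ,\qquad 2\theta+dd^c\psi\geq 0\, .$$
Restriction does not decrease Lelong numbers. Hence $\psi$ has Lelong number at least $\lambda-\nu$ at the nonzero vectors of the line $y$.

\emph{Step 3: extension and passage to the limit.} Let $s_1,\ldots,s_l$ generate $F$ over a small open set $U\subset X$, on which $2\theta=dd^c\rho$. The function $\rho(x)+\psi(\sum c_is_i(x))$ is psh on $(U\cap X_0)\times\C^l$. Psh functions extend across analytic sets of codimension two, so this one is locally bounded above on $U\times\C^l$. The sections $\pi^*s_i$ generate $F'$. Therefore $\psi$ is locally bounded above on the total space of $F'$, and it extends to that space.

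Fix a Hermitian metric on $F'$, with associated form $\eta$. On the compact manifold $\PP(F')$, the function $u_\lambda=(\psi-\nu\log|v|)/(1+\nu)$ satisfies
\begin{equation}\label{e:ul}
dd^cu_\lambda\,\geq\,-\frac{2\pi^*\theta+\nu\eta}{1+\nu}\, .
\end{equation}
Normalize it by $\sup u_\lambda=0$. The right side of \eqref{e:ul} is bounded independently of $\lambda$. So the $u_\lambda$ form a relatively compact family in $L^1$, and their Lelong numbers are bounded by a constant $C$. Thus $\lambda-\nu\leq C(1+\nu)$, which forces $\nu\to\infty$ as $\lambda\to\infty$. By \eqref{e:ul}, any limit of the $u_\lambda$ is then $\eta$-psh.
\end{proof}

\begin{proposition}\label{p:leaves}
Assume that $\dim M=n+r$.
\begin{enumerate}
\item[(i)] If $F$ is a subbundle of $TX$, all its leaves are compact and have finite holonomy.
\item[(ii)] If $K_X$ is trivial, then $\deg_\omega F\leq 0$ for every Gauduchon metric $\omega$.
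\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde M$ be the normalization of $M$, and $p:\widetilde M\to X$ the first projection. At each point of $\Delta_0$, the germ $\Lambda$ is an irreducible component of the germ of $M$. This defines a section $s$ of $p$ over $X_0$, along which $\widetilde M$ is isomorphic to $\Lambda$. For $x\in X_0$, let $M_x\subset X$ be the second projection of the irreducible component of $p^{-1}(x)$ through $s(x)$. It is a compact irreducible analytic set of dimension $r$ which contains the plaque through $x$.

(i) The set $M_x$ is tangent to $F$, by irreducibility, so it is a compact leaf. Similarly, $M$ is tangent to the foliation $0\oplus F$ of $X\times X$. Slide $\Lambda$ along this foliation, following a loop at $x$ in the leaf. The result is a smooth germ of dimension $n+r$ contained in $(M,(x,x))$. On transversals it is the graph of the holonomy of the loop. The germ $(M,(x,x))$ has finitely many irreducible components, so the holonomy group is finite.

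(ii) Because of the section $s$, the general fiber of $p$ is connected. It is also normal, hence irreducible. So $x\mapsto M_x$ defines a meromorphic map from $X$ to its cycle space. At general points this map is constant on plaques, and its fiber through $x$ lies in $M_x$. After modifications we obtain a surjective holomorphic map $f:Y\to B$, where $Y$ is a K\"ahler modification of $X$ and $B$ is smooth, such that $\ker df=F$ generically. Choose a dense Zariski open set $U\subset X_0$, over which $Y\to X$ is an isomorphism, and which $f$ maps to regular values.

For $x\in U$, let $b(x)=\sup|\alpha(x)|^2$. The supremum is over the holomorphic $r$-forms $\alpha$ of $L^2$ norm at most one on the compact fiber of $f$ through $x$, and $\alpha(x)$ is read in a local frame of $(\det F)^{-1}$. A holomorphic volume form on $X$ induces a form on this fiber which is nonzero at $x$. Hence $b>0$. Over the regular values, the $L^2$ metric on $f_*K_{Y/B}$ is semipositive by Griffiths' theorem (see \cite[Theorem 1.2]{Bn}). The function $\log b$ is a local weight of the quotient metric on $K_{Y/B}|_U=(\det F)^{-1}|_U$. So it is psh.

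Take a foliated chart around any point of $X_0$, and a plaque $\Pi$ in it through a point $x\in U$. The set $\Pi\cap U$ is connected, so it lies in a single fiber of $f$. Any $\alpha$ as above is square integrable on $\Pi\cap U$, and thus extends to $\Pi$. The mean value inequality now bounds $b$ uniformly on a smaller chart.

Hence the psh weights $\log b$ extend to $X_0$, and then across codimension two to $X$. So $(\det F)^{-1}$ has a singular metric with positive curvature current, and its degree is nonnegative.
\end{proof}

\section{Vanishing first Chern class and local homogeneity}\label{s:hom}

We now prove Theorem \ref{t:main} and deduce Corollary \ref{c:bundle}.

\begin{proposition}\label{p:ss}
If $X$ is in class $\mathcal C$ and $K_X$ is trivial, then $TX$ is semistable for every Gauduchon metric $\omega$.
\end{proposition}

\begin{proof}
Suppose not, and let $F$ be the maximal destabilizing subsheaf. It is saturated and semistable, of slope $\mu>0$, and all nonzero subsheaves of $TX/F$ have slope less than $\mu$. Choose $\pi:X'\to X$ and $F'$ as in Section \ref{s:fol}. Given a Gauduchon metric $\omega'$ on $X'$, define Gauduchon metrics $\omega_\varepsilon$ by
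$$\omega_\varepsilon^{n-1}\,=\,\pi^*\omega^{n-1}+\varepsilon\,(\omega')^{n-1}\, .$$
Exceptional divisors have zero volume for $\pi^*\omega^{n-1}$. So for any torsion-free sheaf $Q'$ on $X'$,
\begin{equation}\label{e:deg}
\deg_{\omega_\varepsilon}Q'\,=\,\deg_\omega\pi_*Q'+\varepsilon\deg_{\omega'}Q'\, .
\end{equation}
If $Q'$ is a quotient of $F'$, then $\pi_*Q'$ agrees with a quotient of $F$ outside codimension two. It follows that $\mu_{\min}(F')\geq\mu-C\varepsilon$ for $\omega_\varepsilon$, with $C$ constant. Fix $c$ with $\mu/2<c<\mu$. By Theorem \ref{t:metric}(ii), for each small $\varepsilon$ the bundle $F'$ has a metric whose mean curvature for $\omega_\varepsilon$ is at least $c$.

The induced metric on $\bigwedge^2F'$ has mean curvature at least $2c$. Letting $\varepsilon\to 0$ in \eqref{e:deg}, we see that every nonzero torsion-free quotient of $\bigwedge^2F$ has slope at least $2c>\mu$. So the map $\bigwedge^2F\to TX/F$ given by the Lie bracket is zero, and $F$ is a foliation.

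By Lemma \ref{l:max}(i), the bundle $(F')^*$ is not pseudoeffective. Propositions \ref{p:alg} and \ref{p:leaves}(ii) give $\deg_\omega F\leq 0$, contrary to $\mu>0$.
\end{proof}

\begin{proposition}\label{p:split}
Let $X$ and $\omega$ be as in Proposition \ref{p:ss}, and let $F\subset TX$ be a saturated subsheaf of rank $r>0$ and degree zero. Then $\det F$ is unitary flat, and $F$ is a direct summand of $TX$.
\end{proposition}

\begin{proof}
Put $A=\det F$. Let $\gamma$ be a real $dd^c$-closed $(n-1,n-1)$-form. For small real $t$, the form $\omega^{n-1}+t\gamma$ comes from a Gauduchon metric. The corresponding degree of $F$ is $t\int_Xc_1(A,h)\wedge\gamma$. By Proposition \ref{p:ss} it is nonpositive for both signs of $t$, so the integral is zero. By the duality between Bott--Chern and Aeppli cohomology, the Bott--Chern class of $A$ vanishes. Thus $A$ has a flat Hermitian metric.

Let $\Omega$ be a holomorphic volume form. The inclusion of $F$ gives a nonzero section $v$ of $\bigwedge^rTX\otimes A^{-1}$, and hence a nonzero form
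$$\alpha\,=\,\iota_v\Omega\,\in\, H^0(X,\Omega_X^{n-r}\otimes A^{-1})\, .$$
By \eqref{e:hodge}, the class of $\overline\alpha$ in $H^{n-r}(X,A)$ is nonzero. Serre duality and \eqref{e:hodge} then give $\beta\in H^0(X,\Omega^r_X\otimes A)$ with $\int_X\overline\alpha\wedge\overline\beta\wedge\Omega\neq 0$. So the holomorphic function $\beta(v)$ is a nonzero constant.

Where $F$ is a subbundle, consider the homomorphism
$$TX\,\longrightarrow\,\textstyle\bigwedge^{r-1}F^*\otimes A\,\simeq\, F\, ,\qquad w\,\longmapsto\,(\iota_w\beta)|_F\, .$$
Its restriction to $F$ is a nonzero constant multiple of the identity. Since $F$ is reflexive, it extends to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $K_X$ has finite order, there is a finite \'etale Galois cover of $X$ with trivial canonical bundle. Gauduchon metrics pull back to Gauduchon metrics, so $TX$ is semistable by Proposition \ref{p:ss}. A saturated subsheaf $F\subset TX$ of degree zero becomes a direct summand on the cover, by Proposition \ref{p:split}. Averaging a projection over the Galois group shows that $F$ is a direct summand of $TX$. This proves (i).

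By Theorem \ref{t:metric}(i), the bundle $TX$ has a metric of zero mean curvature. The induced metrics on tensor bundles also have zero mean curvature, so holomorphic tensors are parallel. This proves (ii), and Lemma \ref{l:dum} gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bundle}]
By the proof of \cite[Theorem 1.2]{BD2} and the remark following it, the conclusion holds whenever the base, and a finite \'etale cover trivializing its canonical bundle, satisfy (ii) and (iii) of Theorem \ref{t:main}.
\end{proof}

\section{Holonomy and the decomposition theorem}\label{s:dec}

In this section $X$ is in class $\mathcal C$ and $K_X$ is trivial. Fix a Gauduchon metric, and a Hermitian metric on $TX$ with zero mean curvature.

Let $V=T_xX$ for some point $x$. Let $K\subset{\rm U}(V)$ be the closure of the holonomy group of the Chern connection, and let $G\subset{\rm GL}(V)$ be its complexification. Thus $G$ is reductive; denote its Lie algebra by $\g$. The $G$-translates of the holonomy bundle form a principal $G$-subbundle $P$ of the frame bundle. It is holomorphic, because the horizontal spaces of the Chern connection are complex.

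Every associated vector bundle $P\times_GW$ inherits a metric of zero mean curvature. Its holomorphic sections are therefore parallel, and
\begin{equation}\label{e:inv}
H^0(X,P\times_GW)\,=\,W^G\, .
\end{equation}

The first lemma is Calabi's classical argument; compare \cite{BCDG}.

\begin{lemma}\label{l:torus}
If $b_1(X)>0$, then a finite \'etale cover of $X$ is a product $T\times Y$, where $T$ is a compact complex torus of positive dimension.
\end{lemma}

\begin{proof}
By \eqref{e:inv} and reductivity, the pairing between holomorphic vector fields and holomorphic one-forms is perfect. So the homomorphism from $T={\rm Aut}_0(X)$ to the Albanese torus is a local isomorphism. Its kernel is a linear algebraic group \cite[Theorem 5.5]{Fu}, hence finite, and $T$ is a compact torus. The Albanese map is $T$-equivariant, so it is a submersion. For a connected component $Y$ of one of its fibers, the action map $T\times Y\to X$ is \'etale.
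\end{proof}

For a Lie algebra $\mathfrak a\subset\mathfrak{gl}(W)$, the \emph{first prolongation} $\mathfrak a^{(1)}$ is the kernel of the antisymmetrization map $\delta:W^*\otimes\mathfrak a\to\bigwedge^2W^*\otimes W$. We need the following part of the classification of Cartan and Kobayashi--Nagano \cite{KN}. If $\mathfrak a$ is complex and irreducible, and $\mathfrak a^{(1)}\neq 0$, then $\mathfrak a$ is $\mathfrak{sl}(W)$ or $\mathfrak{sp}(W)$, or else $\mathfrak a$ contains the scalars. The role of $\mathfrak a^{(1)}$ in the existence of holomorphic connections is classical; compare \cite{KO}.

\begin{proposition}\label{p:hol}
Assume that $G$ is connected, and that all finite \'etale covers of $X$ have $b_1=0$. Then $V=\bigoplus_{i=1}^kV_i$ and $G=\prod_{i=1}^kG_i$, where $\dim V_i\geq 2$ and $G_i$ is ${\rm SL}(V_i)$ or ${\rm Sp}(V_i)$. None of the corresponding summands $F_i\subset TX$ has identically zero Chern curvature.
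\end{proposition}

\begin{proof}
\emph{Step 1: the prolongation.} Write $V=\bigoplus V_a$ as an orthogonal sum of irreducible submodules, and let $TX=\bigoplus F_a$ be the corresponding splitting. Each $\det F_a$ is unitary flat by Proposition \ref{p:split}. It has finite order, since $b_1(X)=0$. By \eqref{e:inv} and the connectedness of $G$, the image $\mathfrak a_a$ of $\g$ in $\mathfrak{gl}(V_a)$ lies in $\mathfrak{sl}(V_a)$. By Schur's lemma, $\g$ has trivial center. Also $V^G=0$, because $X$ has no nonzero holomorphic one-form.

Regard $t\in\g^{(1)}$ as a symmetric bilinear map $V\times V\to V$ with $t(v,\cdot)\in\g$ for all $v$. For $a\neq b$ we have $t(V_a,V_b)\subset V_a\cap V_b=0$. Hence
$$\g^{(1)}\,=\,\bigoplus_a\g_a^{(1)}\, ,\qquad\text{where}\quad\g_a\,=\,\g\cap\mathfrak{gl}(V_a)\, .$$
If $\g_a^{(1)}\neq 0$, then $\mathfrak a_a^{(1)}\neq 0$, so $\mathfrak a_a$ is $\mathfrak{sl}(V_a)$ or $\mathfrak{sp}(V_a)$. These algebras are simple, and $\g_a$ is a nonzero ideal of $\mathfrak a_a$. So $\g_a=\mathfrak a_a$.

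Number the summands of this kind $V_1,\ldots,V_k$, and let $V_0$ be the sum of all the others. Then $G=G_0\times\prod_{i=1}^k G_i$, with $G_i$ as in the statement and $G_0\subset{\rm SL}(V_0)$ semisimple. Write $\g_0$ for the Lie algebra of $G_0$. We must show that $V_0=0$.

\emph{Step 2: a holomorphic connection.} Let $\tau$ be the torsion of the Chern connection. View its curvature $\Theta$ as a $(0,1)$-form with values in $P\times_G(V^*\otimes\g)$. The first Bianchi identity says that $\delta\Theta=\overline\partial\tau$, up to a sign convention.

By Step 1, the projection $V^*\otimes\g\to V^*\otimes\g_0$ vanishes on $\ker\delta$. Since $G$ is reductive, this projection equals $\varpi\circ\delta$ for some $G$-equivariant linear map $\varpi$. So the $\g_0$-component of $\Theta$ is $\overline\partial(\varpi\tau)$. This component represents the Atiyah class of the $G_0$-bundle $P/\prod_{i\geq 1}G_i$. That bundle therefore has a holomorphic connection. Let $A$ be the pull-back to $P$ of its connection form.

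\emph{Step 3: a flat connection.} Let $\vartheta$ be the $V_0$-component of the tautological one-form on $P$. The forms
$$d\vartheta+A\wedge\vartheta\qquad\text{and}\qquad dA+\tfrac12[A,A]$$
are holomorphic, horizontal and equivariant. By \eqref{e:inv}, together they are given by a constant $G$-equivariant map from $\bigwedge^2V$ to $W=V_0\oplus\g_0$.

This map factors through $\bigwedge^2V_0$. Indeed, for $i\geq 1$ the group $G_i$ acts trivially on $W$, so the map vanishes on $V_i\otimes V_l$ whenever $l\neq i$. The image of $\bigwedge^2V_i$ is fixed by all the factors of $G$, and $W^G=0$.

Consequently, the $W$-valued form $\Upsilon=(\vartheta,A)$ satisfies $d\Upsilon+\frac12[\Upsilon,\Upsilon]=0$ for a constant $G$-invariant skew bracket on $W$. This bracket extends the action of $\g_0$ on $W$. Since $\Upsilon$ is surjective at each point, the equation $d^2\Upsilon=0$ gives the Jacobi identity. So $d+{\rm ad}\,\Upsilon$ is a flat holomorphic connection on $P\times W$. The form $\Upsilon$ is equivariant, and on fundamental vector fields it is the projection $\g\to\g_0$. Hence the connection descends to $P\times_GW$.

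By Theorem \ref{t:camp}, the bundle $P\times_GW$ becomes trivial on a finite \'etale cover. Now $P\times_GV_0$ is a direct summand both of this bundle and of $TX$. If $V_0$ were nonzero, the cover would have a nonzero holomorphic one-form. So $V_0=0$.

Finally, if the Chern connection of some $F_i$ were flat, its holonomy would be finite by Theorem \ref{t:camp}. But that holonomy is Zariski dense in $G_i$.
\end{proof}

\begin{proposition}\label{p:compact}
Keep the assumptions of Proposition \ref{p:hol}. For every nonempty $J\subset\{1,\ldots,k\}$, the subbundle $F_J=\bigoplus_{i\in J}F_i$ is integrable. All its leaves are compact and have finite holonomy.
\end{proposition}

\begin{proof}
A volume form of $V_i$ is $G$-invariant, so it defines a holomorphic form $\Omega_i$ on $X$. The form $\bigwedge_{i\notin J}\Omega_i$ is closed, since $X$ is in class $\mathcal C$. Its kernel $F_J$ is therefore integrable. By Propositions \ref{p:alg} and \ref{p:leaves}(i), it suffices to show that $F_J^*$ is not pseudoeffective.

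Suppose that it is, and take $\Sigma\subset\PP(F_J)$ as in Lemma \ref{l:max}(ii). Choose a point of $\Sigma$, and an index $j$ for which it has a nonzero component in $F_j$. By parallel transport, over every point of $X$ there is $[v]\in\Sigma$ with $v=\sum v_i$ and $v_j\neq 0$.

The fibers of $\Sigma$ are closed and holonomy invariant, hence invariant under $K$. The group $K$ is the product of maximal compact subgroups of the $G_i$. Each of these is a special unitary or compact symplectic group, and acts transitively on the unit sphere of $V_i$. So the equation
$$\sum_{i\in J}\langle\Theta_{F_i}v_i,v_i\rangle\,=\,0$$
remains true when $v_j$ is replaced by any vector of $F_j$ with the same length. Thus $\Theta_{F_j}$ takes scalar values. It is also traceless, so it is identically zero. This contradicts Proposition \ref{p:hol}.
\end{proof}

\begin{lemma}\label{l:prod}
Suppose that $TX=F\oplus\widehat F$, where both summands are integrable and have compact leaves with finite holonomy. Then a finite \'etale cover of $X$ is a product whose factors are tangent to $F$ and $\widehat F$.
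\end{lemma}

\begin{proof}
By Reeb stability, the two leaf spaces are compact orbifolds. Choose a Riemannian metric on each, and add their pull-backs. This gives a metric on $X$ which is locally a product along the two foliations. By de Rham's theorem, the universal cover of $X$ is a corresponding product $L\times\widehat L$. The splitting is holomorphic because the foliations are, and $\pi_1(X)$ acts factorwise.

Let $\Gamma$ and $\widehat\Gamma$ be the subgroups of $\pi_1(X)$ acting trivially on $\widehat L$ and on $L$ respectively. Since $\pi_1(X)$ is countable, some point of $\widehat L$ has stabilizer exactly $\Gamma$. The corresponding leaf of $F$ is $L/\Gamma$, which is therefore compact. Likewise, $\widehat L/\widehat\Gamma$ is compact. So the \'etale cover $(L/\Gamma)\times(\widehat L/\widehat\Gamma)$ of $X$ is compact, hence finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dec}]
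We use induction on the dimension, and may pass freely to finite \'etale covers. Thus we assume that $K_X$ is trivial. If some cover is a torus, we are done. If some cover is a product of two manifolds of positive dimension, both are in class $\mathcal C$ and have trivial canonical bundle, so the induction hypothesis applies.

In the remaining case, Lemma \ref{l:torus} shows that all finite \'etale covers have $b_1=0$. Holonomy gives a surjection from $\pi_1(X)$ to the finite group of components of $K$. On the cover defined by its kernel, $G$ is connected, and Proposition \ref{p:hol} applies. By Proposition \ref{p:compact} and Lemma \ref{l:prod}, we must have $k=1$. So $G={\rm SL}(V)$ with $n\geq 3$, or $G={\rm Sp}(V)$.

Being connected, $G$ is unchanged by further finite \'etale covers. By \eqref{e:inv}, the algebra of holomorphic forms on any such cover is $(\bigwedge V^*)^G$. It is generated by a volume form in the first case, and by a symplectic form in the second. In the first case, a K\"ahler modification of $X$ has no nonzero holomorphic two-form. It is projective by Kodaira's theorem, so $X$ is Moishezon.
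\end{proof}

\begin{remark}
By Theorem \ref{t:camp}, the fundamental groups of the factors $Y_i$ and $Z_j$ have no infinite linear quotient. The recent preprint \cite{OA} states that compact K\"ahler manifolds of Kodaira dimension zero have virtually abelian fundamental group. Granting this, the $Y_i$ and $Z_j$ can be taken to be simply connected.
\end{remark}

\begin{proof}[Proof of Corollary \ref{c:rigid}]
Pull the structure back to the cover given by Theorem \ref{t:dec}. Suppose that this cover is $Y\times X_1$, where $Y$ is one of the $Y_i$ or $Z_j$. By Theorem \ref{t:main}, the local system of Killing fields spans the tangent bundle. Its monodromy along a slice $Y\times\{x_1\}$ is finite by Theorem \ref{t:camp}.

Projecting Killing fields to $TY$, we obtain a nonzero holomorphic vector field on a finite \'etale cover of $Y$. Its contraction with a volume form is a nonzero holomorphic form of degree $\dim Y-1$. No such form exists on a cover of either kind of irreducible factor. So only the torus occurs.
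\end{proof}

\section{Holomorphic Riemannian metrics outside class $\mathcal C$}\label{s:ex}

Holomorphic Riemannian metrics on compact threefolds are locally homogeneous \cite{D2}, and the same was expected in all dimensions \cite{BD2}. The next example shows that Theorem \ref{t:main}(iii) needs a hypothesis on the manifold even for these structures.

\begin{proposition}
For every $n\geq 5$ there is a compact complex $n$-fold with trivial canonical bundle, carrying a holomorphic Riemannian metric which is not locally homogeneous on any nonempty open set.
\end{proposition}

\begin{proof}
Put $\lambda=(3+\sqrt5)/2$ and $t=i\log(\lambda)/\pi$. On $\C^3$, with coordinates $(z,a,v)$, consider the group of translations
$$L\,=\,\mathbb Z\times(\mathbb Z+t\mathbb Z)\times(\tfrac12\mathbb Z+t\mathbb Z)$$
and the affine map
$$B(z,a,v)\,=\,(z+i,\ a+z+\tfrac i2,\ v-a-\tfrac z2)\, .$$
The group $L$ is a lattice in the real hyperplane ${\rm Im}\,z=0$, and the linear part of $B$ preserves it. So $\Gamma=L\rtimes\langle B\rangle$ acts freely, properly and cocompactly on $\C^3$. It preserves $2\,dz\,dv+da^2$.

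Define a homomorphism $\chi:\Gamma\to\mathbb Z$ by $\chi(B)=0$ and, on $L$, by taking the coefficient of $t$ in the second coordinate. The theta function $\vartheta(z)=\sum_{k\in\mathbb Z} e^{-\pi k^2+2\pi ikz}$ has period $1$ and satisfies $\vartheta(z+i)=e^{\pi-2\pi iz}\vartheta(z)$. Hence the function $s=\vartheta(z)e^{2\pi ia}$ satisfies $s\circ\gamma=\lambda^{-2\chi(\gamma)}s$ for $\gamma\in\Gamma$.

The matrix $D={\rm diag}(\lambda,\lambda^{-1})$ is conjugate over $\mathbb R$ to an element of ${\rm SL}(2,\mathbb Z)$. So it preserves a lattice $L'\subset\C^2$. Let $(x,y)$ be the coordinates of $\C^2$, and let $\gamma\in\Gamma$ act on $\C^2/L'$ by $D^{\chi(\gamma)}$. The standard volume form and the metric
$$g\,=\,2\,dz\,dv+da^2+2\,dx\,dy+s\,dx^2$$
both descend to the compact fivefold $(\C^3\times\C^2/L')/\Gamma$.

For the Levi-Civita connection of $g$, the forms $dx$ and $dz$ are parallel. Moreover,
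$$\nabla da\,=\,\tfrac12(\partial_as)\,dx^2\,=\,\pi i\,s\,dx^2\, ,\qquad {\rm Ric}\,=\,-\tfrac12(\partial_a^2s)\,dx^2\,=\,2\pi^2s\,dx^2\, .$$
Where $s\neq 0$, we get $\nabla{\rm Ric}=\beta\otimes{\rm Ric}$ with $\beta=ds/s$. Put $q=\nabla\beta+{\rm Ric}$ and $f=(\log\vartheta)''$. Then $q=f\,dz^2$ and $\nabla q=f'\,dz^3$, so
$$(\nabla q)^{\otimes 2}\,=\,\frac{(f')^2}{f^3}\,q^{\otimes 3}\, .$$
Every local isometry therefore preserves the meromorphic function $(f')^2/f^3$. Now $f$ is a nonconstant elliptic function, and $(f')^2/f^3$ has a pole at each zero of $f$. So this invariant function is nonconstant, and no orbit of the local isometries is open. For $n>5$, take the product with a flat torus; the same formulas hold.
\end{proof}

\end{document}
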